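\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\eps{\varepsilon}
\def\cD{\mathcal D}
\def\cK{\mathcal K}
\def\cF{\mathcal F}
\def\cA{\mathcal A}
\def\sL{\mathscr L}
\def\sN{\mathscr N}
\def\Lh{\mathsf L}
\def\sfp{\mathsf p}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Observability on contact manifolds]{Observability of the Schr\"odinger equation on contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

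\begin{document}

\begin{abstract}
We determine the minimal time of observability of the Schr\"odinger equation for subLaplacians on closed contact three-manifolds and on contact metric manifolds of any dimension. If every subRiemannian geodesic meets the observation region, this time is the length of the longest unobserved segment of a Reeb orbit, divided by the lowest Landau level. For an arbitrary metric on the contact distribution we obtain upper and lower bounds, in terms of trajectories that may change Landau level at crossings. The proof rests on a transport equation that holds on all Landau levels at once. Observability holds up to a finite-dimensional space of eigenfunctions, which is trivial for analytic data. For smooth data it need not be: we construct a contact metric on $\mathbb S^3$ whose subLaplacian has an eigenfunction vanishing on an open set.
\end{abstract}

\maketitle
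\tableofcontents

\section{Introduction}

\subsection{Motivation}

Observability inequalities express that a quantum state can be recovered by watching a region during a finite time. Let $L$ be a self-adjoint operator on $L^2(M)$, let $a\geq0$ be a continuous function on the compact manifold $M$, and set $\omega=\{a>0\}$. The Schr\"odinger equation is \emph{observable in time $T$} if there is $C>0$ such that
\begin{equation}\label{eq:obs}
\|u^0\|^2\leq C\int_0^T\|a\,e^{-itL}u^0\|^2\,dt
\end{equation}
for all $u^0\in L^2(M)$. By duality, this is equivalent to the exact controllability of $i\partial_tu=Lu+af$ in time $T$.

For the Laplace--Beltrami operator, Lebeau \cite{Leb} proved that \eqref{eq:obs} holds for every $T>0$ as soon as all geodesics meet $\omega$. SubLaplacians behave differently. Their Schr\"odinger flow need not disperse \cite{BGX}, and the corresponding wave equations are not observable \cite{Let}. Burq and Sun \cite{BS} discovered a positive minimal time for the Grushin operator observed from horizontal strips, and computed it; see \cite{LS} for other Baouendi--Grushin operators. Fermanian Kammerer and Letrouit \cite{FKL} computed the minimal time on compact quotients of groups of Heisenberg type, with an analytic potential. These results rely on separation of variables or on the group structure. For the heat equation, minimal times have recently been studied on almost-Riemannian surfaces \cite{BHT}. To our knowledge, the minimal time for the Schr\"odinger equation on a general contact manifold has remained unknown, even in dimension three.

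\medskip

We consider a closed connected contact manifold $(M^{2d+1},\eta)$ with Reeb vector field $R$, a smooth metric $g$ on $\cD=\ker\eta$, a smooth positive density $\nu$ and a smooth real potential $V$. We set
\[
L=-\Delta_{sR}+V,\qquad \Delta_{sR}=\dv_\nu\nabla_{sR}.
\]
The endomorphism $J$ of $\cD$ defined by $d\eta(X,Y)=g(X,JY)$ has eigenvalues $\pm ib_j(x)$, with $0<b_1\leq\dots\leq b_d$. The \emph{Landau levels} are the functions
\[
E_\alpha(x)=\sum_{j=1}^d(2\alpha_j+1)\,b_j(x),\qquad\alpha\in\N^d.
\]
Denoting by $g^*$ the cometric on $T^*M$, we shall use the analogue of Lebeau's condition:
\begin{itemize}
\item[(G)] every orbit of the Hamiltonian flow of $g^*$ in $\{g^*=1\}$ passes over $\omega$.
\end{itemize}
Let $\ell(\omega)\in[0,+\infty]$ be the supremum of the $s\geq0$ such that some Reeb orbit stays in $M\setminus\omega$ for a time $s$, with $\ell(M)=0$. Let $\sN$ be the span of the eigenfunctions of $L$ that vanish on $\omega$. Our main result is the following.

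\begin{theorem}\label{thm:main}
Assume that $b_1,\dots,b_d$ are constant, so that $E_0=b_1+\dots+b_d$ is constant. Let $T>0$.
\begin{itemize}
\item[(i)] If {\rm(G)} holds and $T>\ell(\omega)/E_0$, then $\sN$ is finite-dimensional and \eqref{eq:obs} holds for all $u^0\perp\sN$.
\item[(ii)] If $T\leq\ell(\omega)/E_0$, then \eqref{eq:obs} fails on every closed subspace of finite codimension.
\end{itemize}
If $M,\cD,g,\nu,V$ are real-analytic and {\rm(G)} holds, the equation is observable in time $T$ if and only if $T>\ell(\omega)/E_0$.
\end{theorem}

Multiplying $\eta$ by a positive function multiplies all the $b_j$ by that function. Hence the theorem applies to \emph{every} metric in dimension three, after normalizing $\eta$. It also applies to all contact metric manifolds, for which $b_j=1$ and $E_0=d$. These include the strongly pseudoconvex CR manifolds with their Levi metric. If $a$ is replaced by the indicator function of an open set $\omega$, then by comparison (i) still holds, and so does (ii) for $T<\ell(\overline\omega)/E_0$.

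For a general metric, each Landau level carries its own flow, and the levels may cross. In Section~\ref{subsect:traj} we define \emph{Landau trajectories}. They follow the Reeb field of $\eta/E_\alpha$ away from crossings and solve a differential inclusion at crossings. Those that avoid crossings are called \emph{regular}. We denote by $T^+(\omega)$ the longest time that a Landau trajectory can spend outside $\omega$; see Definition~\ref{def:traj}.

\begin{theorem}\label{thm:general}
Let $g$ be any smooth metric on $\cD$, and let $T>0$.
\begin{itemize}
\item[(i)] If {\rm(G)} holds and $T>T^+(\omega)$, then $\sN$ is finite-dimensional and \eqref{eq:obs} holds for all $u^0\perp\sN$.
\item[(ii)] If a regular Landau trajectory of duration $T$ lies over $M\setminus\omega$, then \eqref{eq:obs} fails on every closed subspace of finite codimension.
\end{itemize}
\end{theorem}

The lowest level never crosses another one. So (ii) gives a positive lower bound on the time, on every contact manifold, unless $\omega$ is dense. The two parts are complementary whenever $T^+(\omega)$ is attained by a regular trajectory. Under a mild condition on $\omega$, this happens on a $C^1$ neighborhood of the metrics of Theorem~\ref{thm:main}; see Proposition~\ref{prop:open}.

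For analytic data, $\sN=\{0\}$ by Bony's unique continuation theorem \cite{Bony}. Bahouri \cite{Bah} showed that unique continuation for a sum of squares can be destroyed by adding a smooth potential. The next result shows that it can fail for the subLaplacian itself, and that $\sN$ cannot be removed from our statements.

\begin{theorem}\label{thm:ucp}
Let $\eta$ and $\nu$ be the standard contact form and volume on $\mathbb S^3\subset\mathbb C^2$.
\begin{itemize}
\item[(i)] There are smooth metrics $g$ on $\cD$, arbitrarily $C^\infty$-close to the round one and with the same area form, for which $\Delta_{sR}$ has an eigenfunction vanishing on $\{|z_1|\leq|z_2|\}$.
\item[(ii)] There are smooth data $g,\tilde\nu,V,a$ on $(\mathbb S^3,\eta)$, with $b_1$ constant, such that {\rm(G)} holds, $\ell(\omega)<\infty$ and $\sN\neq\{0\}$.
\end{itemize}
\end{theorem}

\begin{remark}
As in the Riemannian case, we use (G) as a sufficient condition and do not claim that it is necessary. On nilmanifolds, the corresponding assumption in \cite{FKL} involves only the straight horizontal lines, and we do not recover this refinement. We also do not decide what happens between the two bounds of Theorem~\ref{thm:general} when they differ.
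\end{remark}

\subsection{Strategy of the proof}

The guiding idea is the one used by Benedetto \cite{Ben} to prove quantum ergodicity on contact metric manifolds. The symbol of the subLaplacian is a harmonic oscillator, and on the range of its $n$-th spectral projector the subLaplacian acts like $(2n+d)|R|$. A state in this range therefore travels along the Reeb flow at speed $2n+d$. The lowest level is the slowest, which explains the value $\ell(\omega)/d$. Earlier forms of this picture appear in \cite{CHT,AR} in dimension three, and in \cite{FKF} on groups of Heisenberg type.

For quantum ergodicity one may discard the high levels, because they contain a small proportion of the eigenfunctions. Observability concerns every state. We must therefore follow the dynamics as the level tends to infinity, up to the regime where the geodesic flow takes over. For general metrics we must also follow it through crossings, where the projectors are not smooth.

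For these reasons we do not quantize the Landau projectors. At energy $\hbar^{-2}$ we record the position $x$ and the value $\sigma$ of $-i\hbar^2R$, which is the inverse of the Landau level up to sign. We obtain a measure $\mu$ in the variables $(t,x,\sigma)$, and a matrix $\Theta$ describing the covariance of the horizontal momentum. The projectors, frozen at a point, determine the possible values of $\Theta$ (Proposition~\ref{prop:landau}). Commuting $L$ with contact vector fields then gives a transport equation (Theorem~\ref{thm:egorov}), which for constant $b_j$ reads
\[
\sigma\,\partial_t\mu+R\mu=0.
\]
It remains meaningful at $\sigma=0$, where all the high levels accumulate. Condition (G) is used only to justify it there.

The support of $\mu$ is then a union of Landau trajectories. This step resembles the propagation along non-unique bicharacteristics in \cite{BDL}. The passage from high frequencies to \eqref{eq:obs} follows \cite{Leb,BLR}.

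\subsection{Organization of the paper}

Section~\ref{sect:contact} introduces the Landau projectors and trajectories and gives examples. Section~\ref{sect:measures} constructs the limit measures. The transport equation is proved in Section~\ref{sect:egorov}, and Theorems~\ref{thm:main} and~\ref{thm:general} in Section~\ref{sect:obs}. Theorem~\ref{thm:ucp} is proved in Appendix~\ref{sect:ucp}.

\section{Contact subRiemannian structures}\label{sect:contact}

\subsection{Darboux frames and subLaplacians}

Conjugating $L$ by a positive function changes the density and the potential, and does not affect the statements to be proved. We may thus assume that $\nu=|\eta\wedge(d\eta)^d|$. Adding a constant to $V$, we also assume $L\geq1$.

Let $\Omega=\left(\begin{smallmatrix}0&I_d\\-I_d&0\end{smallmatrix}\right)$. In a Darboux chart $(z,r)\in\R^{2d}\times\R$ we have
\[
\eta=dr+\tfrac12\sum_k(\Omega z)_k\,dz_k,\qquad R=\partial_r.
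\]
The fields $X_k=\partial_{z_k}-\frac12(\Omega z)_k\partial_r$ span $\cD$, are divergence free, and satisfy
\[
[X_k,X_l]=\Omega_{kl}R,\qquad [R,X_k]=0.
\]
More generally, a local frame of $\cD$ is called \emph{symplectic} if $d\eta(X_k,X_l)=-\Omega_{kl}$. We write $G$ for the inverse of the matrix $(g(X_k,X_l))$. In a Darboux chart,
\[
L=-\sum_{k,l}X_kG^{kl}X_l+V.
\]

For a covector $\xi$, let $\xi^\sharp=\sum\Omega_{kl}\,\xi(X_l)X_k\in\cD$. This vector is characterized by $d\eta(\xi^\sharp,\cdot)=-\xi$ on $\cD$, and we have $\xi_1(\xi_2^\sharp)=-\xi_2(\xi_1^\sharp)$. The \emph{contact vector field} of a function $f$ is
\[
Z_f=fR+(df)^\sharp.
\]
If $f>0$, it is the Reeb field of $\eta/f$. Let $S_f$ be the symmetric part of the matrix $(X_kX_lf)$, whose antisymmetric part is $\frac12(Rf)\Omega$. A direct computation in a Darboux chart gives
\begin{equation}\label{eq:bracket}
[Z_f,X_l]=-\tfrac12(Rf)X_l-\sum_k(\Omega S_f)_{kl}X_k.
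\end{equation}

\subsection{Landau projectors}

On $L^2(\R^d_y)$ let $\sfp_j=-i\partial_{y_j}$ and $\sfp_{d+j}=y_j$, so that $[\sfp_k,\sfp_l]=-i\Omega_{kl}$. For a real symmetric matrix $Q$ we write $Q[\sfp]=\sum\sfp_kQ^{kl}\sfp_l$. Given a symplectic frame, the oscillator $H_x=G(x)[\sfp]$ has eigenvalues $E_\alpha(x)$, by Williamson's theorem. Its spectral projectors $\Pi(x,E)$ are the \emph{Landau projectors}. We have
\begin{equation}\label{eq:fast}
i\big[H_x,Q[\sfp]\big]=2\,\cF(Q)[\sfp],\qquad\text{where }\ \cF(Q)=G\Omega Q-Q\Omega G.
\end{equation}
We introduce the compact set
\[
\sL=\{(x,\sigma)\in M\times\R:\ \sigma=0\ \text{ or }\ |\sigma|^{-1}=E_\alpha(x)\text{ for some }\alpha\}.
\]
A point of $\sL$ with $\sigma>0$ is \emph{regular} if, near this point, $\sL$ is the graph $\sigma=1/E(x)$ of a smooth function. The regular points form a manifold $\sL_{\rm reg}$, which is open in $\sL$. It contains the graph of $1/E_0$, since $E_0(x)$ is a simple eigenvalue.

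\begin{definition}
Let $(x,\sigma)\in\sL$. If $\sigma\neq0$, let $\cK(x,\sigma)$ be the convex hull of the matrices
\[
\big(|\sigma|\operatorname{Re}\langle\sfp_k\psi,\sfp_l\psi\rangle\big)_{k,l},\qquad\psi\in\operatorname{Ran}\Pi(x,|\sigma|^{-1}),\quad\|\psi\|=1.
\]
Let $\cK(x,0)$ be the set of real symmetric matrices $\Theta\geq0$ such that $\tr(G\Theta)=1$ and $\tr(\cF(Q)\Theta)=0$ for all symmetric $Q$. In both cases we set
\[
\Xi(x,\sigma)=\{\tr(\Theta\,dG(x)):\Theta\in\cK(x,\sigma)\}\subset T_x^*M.
\]
\end{definition}

\begin{lemma}\label{lem:Xi}
\begin{itemize}
\item[(i)] We have $\cK(x,\sigma)\subset\cK(x,0)$. The sets $\Xi(x,\sigma)$ do not depend on the symplectic frame. They are nonempty, convex and uniformly bounded, and their graph over $\sL$ is closed.
\item[(ii)] At a regular point, $\Xi(x,\sigma)=\{dE(x)/E(x)\}$.
\item[(iii)] If the $b_j$ are constant, then $\Xi=\{0\}$ on $\sL$.
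\end{itemize}
\end{lemma}

\begin{proof}
(i) The inclusion follows by taking the expectation of \eqref{eq:fast} in an eigenvector. Convexity and boundedness are clear, and the graph of $\cK(\cdot,0)$ is closed. Suppose $(x_n,\sigma_n)\to(x,\sigma)$ with $\sigma\neq0$. The corresponding unit eigenvectors are bounded in the common domain of the oscillators, which embeds compactly in their form domain. A subsequence therefore converges in the form domain to a unit eigenvector of $H_x$. With Carath\'eodory's theorem, this shows that the graph of $\cK$ is closed.

If $X'=AX$ is another symplectic frame, then $G=A^{\mathsf T}G'A$. We have $\cK'=A\cK A^{\mathsf T}$, by metaplectic covariance \cite{Fol} if $\sigma\ne0$ and directly if $\sigma=0$. Moreover $A^{-1}dA=\Omega Q$ with $Q$ symmetric, so that
\[
dG=A^{\mathsf T}(dG')A+\cF(Q).
\]
Hence $\tr(\Theta\,dG)=\tr(A\Theta A^{\mathsf T}dG')$ for $\Theta\in\cK(x,0)$.

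(ii) Move $x$ in a direction $v$. By first-order perturbation theory \cite{Kato}, the derivatives of the eigenvalues issuing from $E(x)$ are the eigenvalues of $\Pi\,(dG(v))[\sfp]\,\Pi$ on the range of $\Pi=\Pi(x,E(x))$. At a regular point they all equal $dE(v)$. This operator is therefore $dE(v)\Pi$.

(iii) The eigenspaces of $J^2$ are smooth subbundles, and $J/b_j$ is an orthogonal complex structure on each of them. Rescaled unitary frames of these subbundles give a smooth symplectic frame in which $G$ is constant.
\end{proof}

\subsection{Landau trajectories}\label{subsect:traj}

\begin{definition}\label{def:traj}
A \emph{Landau trajectory} is a Lipschitz curve $s\mapsto(x(s),\sigma(s))\in\sL$ such that, for almost every $s$,
\begin{equation}\label{eq:inclusion}
\dot x=R+\xi^\sharp,\qquad\dot\sigma=-\sigma\,\xi(R)\qquad\text{for some }\xi\in\Xi(x,\sigma).
\end{equation}
Its \emph{duration} is $\int|\sigma|\,ds$. It is \emph{regular} if it is defined on a compact interval and lies in $\sL_{\rm reg}$. We let $T^+(\omega)$ be the supremum of the durations of the Landau trajectories lying over $M\setminus\omega$. We set $T^+(\omega)=+\infty$ if one of them is defined on an unbounded interval, and $T^+(M)=0$.
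\end{definition}

Since $|\dot\sigma|\leq C|\sigma|$, the function $\sigma$ vanishes either identically or nowhere. On $\sL_{\rm reg}$ we can use the time $t=\int\sigma\,ds$ as a parameter. By Lemma~\ref{lem:Xi}(ii), equation \eqref{eq:inclusion} then becomes the flow of
\begin{equation}\label{eq:regular}
\mathcal Z=Z_E-\frac{RE}{E}\,\partial_\sigma.
\end{equation}
This field is tangent to $\sL_{\rm reg}$, because $Z_EE=E\,RE$.

\subsection{Examples}

The first example shows that our assumptions can be met on every contact manifold.

\begin{proposition}\label{prop:ball}
Fix a Darboux chart. There is $\delta>0$, depending only on $C^1$ bounds for $G$ and $G^{-1}$, such that {\rm(G)} holds and $T^+(\omega)<\infty$ whenever $M\setminus\omega\subset\{|z|+|r|\leq\delta\}$.
\end{proposition}

\begin{proof}
Let $D=2rR+\sum z_kX_k$, so that $[D,X_k]=-X_k$. Let $\zeta(t)$ be an orbit in $\{g^*=1\}$ that stays over the ball, and write $\zeta_k=\zeta(X_k)$. For small $\delta$,
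\[
\frac d{dt}\zeta(D)=2-\sum(DG^{kl})\zeta_k\zeta_l\geq1,\qquad\Big|\frac d{dt}\zeta(R)\Big|=\Big|\sum(RG^{kl})\zeta_k\zeta_l\Big|\leq C.
\]
On the other hand $|\zeta(D)|\leq C\delta(1+|\zeta(R)|)$. If $C^2\delta<1$, these bounds are incompatible as $t\to+\infty$. Along a Landau trajectory over the ball we have $\dot r=1+O(\delta)$, which bounds its length.
\end{proof}

The second example gives metrics with variable $b_j$, and possibly with crossings, for which Theorem~\ref{thm:general} is sharp.

\begin{proposition}\label{prop:open}
Let $g_0$ have constant $b_j$. Assume that $\ell(\omega)<\infty$ and $E_0\,\ell(\omega)<(E_0+2b_1)\,\ell(\overline\omega)$. Then, for every $g$ that is $C^1$-close enough to $g_0$, the time $T^+(\omega)$ is finite and is attained by a regular trajectory in the lowest level.
\end{proposition}

\begin{proof}
Let $\eps>0$, and let $E_0,b_1$ refer to $g_0$. In frames where $G$ is constant for $g_0$, we see that $\Xi\to\{0\}$ uniformly as $g\to g_0$. By Ascoli's theorem, for $g$ close to $g_0$, the trajectories over the closed set $M\setminus\omega$ have parameter length at most $\ell(\omega)+\eps$.

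The two sheets of the lowest level are isolated in $\sL$. A trajectory outside them satisfies $|\sigma|\leq(E_0+2b_1-\eps)^{-1}$. If it lies over $M\setminus\omega$, its duration is therefore at most $(\ell(\omega)+\eps)/(E_0+2b_1-\eps)$. On the other hand, a Reeb segment in $M\setminus\overline\omega$ of nearly maximal length is shadowed by a trajectory in the lowest level, whose duration is at least $(\ell(\overline\omega)-\eps)/(E_0+\eps)$. For small $\eps$ the second quantity is the larger. The supremum over the lowest level is attained by compactness.
\end{proof}

\section{Semiclassical measures}\label{sect:measures}

\subsection{Semiclassical differential operators}

Let $\cA$ be the algebra generated by the parameter $\hbar\in(0,1]$, the smooth functions on $M$, and the operators $\hbar X$ with $X$ a section of $\cD$. Coefficients are allowed to depend smoothly on $t$. We write $A\equiv B$ if $A-B\in\hbar\cA$. We set
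\[
\Lh=\hbar^2L,\qquad\tau=-i\hbar^2R,\qquad P_k=-i\hbar X_k,\qquad Q[P]=\sum P_kQ^{kl}P_l,
\]
the last two in a Darboux chart. There,
\[
\Lh=G[P]+\hbar^2V,\qquad[P_k,P_l]=-i\Omega_{kl}\tau.
\]
In particular $\tau\in\cA$. The Reeb flow $\Phi_s$ preserves $\nu$ and $\cD$. So $\tau$ is self-adjoint, and for $A\in\cA$ and $f\in C^\infty(M)$,
\[
[\tau,A]\in\hbar^2\cA,\qquad[f,A]\in\hbar\cA.
\]

We use the maximal hypoellipticity theorem of Rothschild and Stein \cite{RS}: a product $Y$ of $2n$ sections of $\cD$ satisfies $\|Yv\|\leq C(\|L^nv\|+\|v\|)$. Products of odd length are handled by integration by parts. Thus, for each $A\in\cA$, there are $n$ and $C$ independent of $\hbar$ such that
\begin{equation}\label{eq:RS}
\|Av\|\leq C(\|\Lh^nv\|+\|v\|).
\end{equation}
We can take $n=1$ if $A$ contains at most two horizontal derivatives, in particular if $A=\tau$.

\begin{definition}
An \emph{admissible family} is a family $u_\hbar(t)=e^{-itL}u_\hbar^0$, indexed by a sequence $\hbar\to0$, such that $u^0_\hbar$ is smooth, $\|u_\hbar^0\|=1$, and $\|\Lh^n(\Lh-1)u_\hbar^0\|\to0$ for every $n\geq0$.
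\end{definition}

For such a family and $A\in\cA$, \eqref{eq:RS} shows that $Au_\hbar$ is bounded and $A(\Lh-1)u_\hbar\to0$ in $L^2(M)$, locally uniformly in $t$. If $B(t)$ is compactly supported in time, the equation gives
\begin{equation}\label{eq:heis}
\int_\R\big\langle(\partial_tB+i[L,B])u_\hbar,u_\hbar\big\rangle\,dt=0.
\end{equation}

\subsection{Limit measures}

For a function $q=\sum_nf_n(t,x)\sigma^n$, polynomial in $\sigma$ and with $f_n\in C_c^\infty(\R\times M)$, we write $\Op(q)=\sum f_n\tau^n$. These operators are central in $\cA$ modulo $\hbar\cA$.

\begin{lemma}\label{lem:measure}
Let $(u_\hbar)$ be admissible. After extraction, there is a measure $\mu=\mu_t(dx,d\sigma)\,dt$, where the $\mu_t$ are probability measures supported in a fixed compact set, such that
\[
\int\langle\Op(q)u_\hbar,u_\hbar\rangle\,dt\to\int q\,d\mu.
\]
In each Darboux chart there is a measurable real symmetric matrix $\Theta\geq0$, with $\tr(G\Theta)=1$, such that
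\[
\int\langle\Op(q)Q[P]u_\hbar,u_\hbar\rangle\,dt\to\int q\tr(Q\Theta)\,d\mu
\]
for $q$ supported over the chart and $Q$ smooth and symmetric.
\end{lemma}

\begin{proof}
For $\beta\in C_c^\infty(\R)$, Fourier inversion gives $\|[\beta(\tau),f]\|=O(\hbar^2)$. So $f\mapsto f$ and $\beta\mapsto\beta(\tau)$ are commuting $*$-homomorphisms into the $C^*$-algebra of bounded sequences of operators on $L^2(\R\times M)$, taken modulo sequences that tend to zero. They define a $*$-homomorphism on $C_0(\R\times M\times\R)$. After extraction, the limits of
\[
\int\langle f\beta(\tau)u_\hbar,u_\hbar\rangle\,dt\qquad\text{and}\qquad\int\langle f\beta(\tau)P_ku_\hbar,P_lu_\hbar\rangle\,dt
\]
are therefore given by a positive measure $\mu$ and a nonnegative Hermitian matrix of measures $(m_{kl})$.

Since $(\Lh-1)\tau^nu_\hbar\to0$, an induction using \eqref{eq:RS} gives $\limsup\|\tau^nu_\hbar\|\leq C_0^n$, with $C_0$ independent of $n$. Commuting $P_k$ with $\tau^n$, we also get $\limsup\|\tau^nP_ku_\hbar\|\leq CC_0^n$ locally in the chart. Hence the spectral region $|\tau|\geq2C_0$ contributes nothing in the limit, even with polynomial weights. This allows polynomial $\beta$, and shows that the marginal of $\mu$ in $t$ is $dt$.

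Finally, $(\Lh-1)u_\hbar\to0$ gives $\sum G^{kl}m_{kl}=\mu$. So $m_{kl}$ has a bounded density with respect to $\mu$, and we let $\Theta$ be its real part.
\end{proof}

The integrands above are bounded uniformly in $t$, so the limits still hold with sharp cutoffs in time. In particular,
\begin{equation}\label{eq:limitobs}
\int_0^T\|au_\hbar\|^2\,dt\to\int_{0<t<T}a^2\,d\mu.
\end{equation}
Under a change of chart $X'=AX$, the matrix $\Theta$ becomes $A\Theta A^{\mathsf T}$.

\subsection{Localization on the Landau levels}

\begin{proposition}\label{prop:landau}
The measure $\mu$ is supported in $\R\times\sL$, and $\Theta\in\cK(x,\sigma)$ at $\mu$-almost every point with $\sigma\neq0$.
\end{proposition}

\begin{proof}
Fix a constant symmetric matrix $Q$. For $\sigma\neq0$, let $m_Q(x,\sigma)$ be the minimum of $\tr(Q\Theta')$ over $\Theta'\in\cK(x,\sigma)$, with $m_Q=+\infty$ outside $\sL$. Fix $(x_0,\sigma_0)$ with $\sigma_0\neq0$, and a real number $c<m_Q(x_0,\sigma_0)$.

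We claim that there is $N$ such that, for all $\sigma\in\R$ and all Schwartz functions $\psi$ of norm one,
\begin{equation}\label{eq:model}
|\sigma|\langle Q[\sfp]\psi,\psi\rangle+N\|(|\sigma|H_{x_0}-1)\psi\|^2+N(\sigma-\sigma_0)^2\geq c.
\end{equation}
If not, choose $\sigma_N,\psi_N$ violating \eqref{eq:model} for each $N$. The first term is bounded in absolute value by $C+C\|(|\sigma|H_{x_0}-1)\psi\|$. Hence $\sigma_N\to\sigma_0$ and $(|\sigma_N|H_{x_0}-1)\psi_N\to0$. A subsequence of $\psi_N$ converges in the form domain to a unit vector $\psi$ in the range of $\Pi(x_0,|\sigma_0|^{-1})$. This vector satisfies $|\sigma_0|\langle Q[\sfp]\psi,\psi\rangle\leq c$, which contradicts the choice of $c$.

Take the Fourier transform in $r$, so that $\tau$ becomes a number $\sigma$. By the Stone--von Neumann theorem \cite{Fol}, the $P_k$ become unitarily equivalent to $|\sigma|^{1/2}\sfp_k\otimes1$ if $\sigma>0$, and to the complex conjugate operators if $\sigma<0$. Thus \eqref{eq:model} gives, for $v$ smooth and compactly supported in the chart,
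\[
\langle Q[P]v,v\rangle+N\|(G(x_0)[P]-1)v\|^2+N\|(\tau-\sigma_0)v\|^2\geq c\|v\|^2.
\]
We apply this to $v=\Op(q)u_\hbar$, with $q$ supported over the ball of radius $\delta$ around $x_0$. Since $(\Lh-1)v\to0$, estimate \eqref{eq:RS} yields
\[
\|(G(x_0)[P]-1)v\|\leq C\delta\sum_{k,l}\|P_kP_lv\|+o(1)\leq C'\delta\|v\|+o(1),
\]
where $C'$ does not depend on $q$ or $\delta$. Integrating in time and passing to the limit, we obtain
\[
\int\Big(\tr(Q\Theta)-c+NC'^2\delta^2+N(\sigma-\sigma_0)^2\Big)|q|^2\,d\mu\geq0.
\]
By density, the bracket is nonnegative almost everywhere over the ball. So, for any $c'<c$, we have $\tr(Q\Theta)\geq c'$ almost everywhere over a neighborhood of $(x_0,\sigma_0)$.

For rational $c'$, the set $\{\sigma\neq0,\ m_Q>c'\}$ is covered by countably many such neighborhoods. Therefore $\tr(Q\Theta)\geq m_Q(x,\sigma)$ almost everywhere on $\{\sigma\neq0\}$, simultaneously for all rational $Q$. At such a point $m_Q$ is finite, so $(x,\sigma)\in\sL$. Then $\Theta\in\cK(x,\sigma)$, since this set is compact and convex.
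\end{proof}

\section{Egorov theorem}\label{sect:egorov}

In this section $(u_\hbar)$ is an admissible family, with limits $\mu$ and $\Theta$.

\subsection{High Landau levels}

Proposition~\ref{prop:landau} gives no information at $\sigma=0$. This is where (G) is needed.

\begin{proposition}\label{prop:high}
Assume {\rm(G)} and $\int_0^T\|au_\hbar\|^2dt\to0$. Then $\Theta\in\cK(x,\sigma)$ at $\mu$-almost every point with $0<t<T$.
\end{proposition}

\begin{proof}
\emph{Step 1: no mass at frequencies $O(1/\hbar)$.} Let $\Op_\hbar$ be a standard semiclassical quantization on $M$ \cite{Zwo}. After extraction, there is a positive measure $m$ on $(0,T)\times T^*M$ such that
\[
\int\theta(t)\langle\Op_\hbar(c)u_\hbar,u_\hbar\rangle\,dt\to\int\theta c\,dm
\]
for $\theta\in C_c^\infty(0,T)$ and $c\in C_c^\infty(T^*M)$. It is supported in $\{g^*=1\}$ and vanishes over $\omega$. Applying \eqref{eq:heis} to $B=\hbar\,\theta\Op_\hbar(c)$ gives $\int\theta\{g^*,c\}\,dm=0$. The flow of $g^*$ is complete, because $|\frac d{dt}\zeta(R)|\leq Cg^*$ along its orbits. So $m$ is invariant under this flow, and (G) forces $m=0$. Thus $\Op_\hbar(c)u_\hbar\to0$ in $L^2_{\rm loc}((0,T);L^2(M))$.

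Now let $w_\hbar(t)$ be supported in a fixed compact subinterval of $(0,T)$. Suppose that $w_\hbar$ and $\hbar Yw_\hbar$ are bounded in $L^2(M)$, uniformly in $t$, for every vector field $Y$. If $c$ is a standard cutoff to $|\zeta|\leq N$, then $\|(1-\Op_\hbar(c)^*)w_\hbar\|\leq C/N+o(1)$. Letting $\hbar\to0$ and then $N\to\infty$, we conclude that
\begin{equation}\label{eq:escape}
\int\langle w_\hbar,u_\hbar\rangle\,dt\to0.
\end{equation}

\emph{Step 2: averaging.} For $K\geq1$, let
\[
\rho=K\hbar\,(\tau+iK\hbar)^{-1},\qquad\text{that is,}\qquad\rho v=-i\int_0^\infty e^{-s}\,v\circ\Phi_{s\hbar/K}\,ds.
\]
Consider the norm given by the $L^2$ norms of the products of at most $n$ operators $\hbar X$, with $X$ in a finite spanning family of sections of $\cD$. Since $\Phi_s$ preserves $\cD$, composition with $\Phi_s$ is bounded for this norm by $C_ne^{C_n|s|}$, uniformly in $\hbar$. So $\rho$ is bounded for this norm, uniformly in $K\ge1$ and in small $\hbar$. We also have
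\[
\tau\rho=K\hbar(1-i\rho),\qquad[\Lh,\rho]=-(K\hbar)^{-1}\rho\,[\Lh,\tau]\,\rho.
\]

Let $Q(t,x)$ be symmetric and compactly supported in the product of $(0,T)$ and a Darboux chart. Set $B=Q[P]$ and $B'=\cF(Q)[P]$. The computation that gives \eqref{eq:fast} shows that $i[\Lh,B]=2B'\tau+\hbar A_1$ with $A_1\in\cA$. Also $[\Lh,\tau]=\hbar^2A_2$ with $A_2\in\cA$. Therefore
\[
\frac i{K\hbar}[\Lh,B\rho]=2B'-2iB'\rho+\frac1KA_1\rho-\frac i{K^2}B\rho A_2\rho.
\]
Take the expectation in $u_\hbar$ and integrate in time. By \eqref{eq:heis}, the left-hand side gives $O(\hbar)$. The last two terms give $O(1/K)$, uniformly in $\hbar$.

For fixed $K$, the function $w_\hbar=B'\rho u_\hbar$ satisfies the assumptions of \eqref{eq:escape}. Indeed its horizontal derivatives are controlled, and
\[
\hbar Rw_\hbar=iKB'(1-i\rho)u_\hbar+\hbar[R,B']\rho u_\hbar
\]
is bounded. Letting $\hbar\to0$ and then $K\to\infty$, we get $\int\tr(\cF(Q)\Theta)\,d\mu=0$. The integrand vanishes on $\{\sigma\neq0\}$, by Proposition~\ref{prop:landau} and Lemma~\ref{lem:Xi}(i). Since $Q(t,x)$ is arbitrary, $\Theta\in\cK(x,0)$ almost everywhere on $\{\sigma=0\}$.
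\end{proof}

\subsection{The transport equation}

Wherever $\Theta\in\cK(x,\sigma)$, the covector $\xi=\tr(\Theta\,dG)\in\Xi(x,\sigma)$ is independent of the chart. For a function $\varphi(t,x,\sigma)$ we set
\[
\mathcal X\varphi=\sigma\partial_t\varphi+(R+\xi^\sharp)\varphi-\xi(R)\,\partial_\sigma(\sigma\varphi).
\]

\begin{theorem}\label{thm:egorov}
\begin{itemize}
\item[(i)] Under the assumptions of Proposition~\ref{prop:high},
\[
\int\mathcal X\varphi\,d\mu=0\qquad\text{for all }\varphi\in C_c^\infty((0,T)\times M\times\R).
\]
\item[(ii)] Assume instead that $\langle f\tau^nu_\hbar^0,u_\hbar^0\rangle\to f(x_0)\sigma_0^n$ for all $f\in C^\infty(M)$ and $n\geq0$. Then
\[
\int_{t>0}\mathcal X\varphi\,d\mu=-\sigma_0\,\varphi(0,x_0,\sigma_0)
\]
for all $\varphi\in C_c^\infty(\R\times M\times\R)$ vanishing near $\sigma=0$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $f(t,x)$ be real and supported over a Darboux chart, and set $\varphi=f\sigma^n$. We use the observable
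\[
B=-i\hbar^2Z_f\,\tau^n\equiv f\tau^{n+1}.
\]
By \eqref{eq:bracket},
\[
i[L,-i\hbar^2Z_f]=-[Z_f,\Lh]\equiv\big((Rf)G-Z_fG+\Omega S_fG-GS_f\Omega\big)[P].
\]
The key identity is
\[
\Omega S_fG-GS_f\Omega=\cF(\Omega S_f\Omega).
\]
It shows that the second derivatives of $f$ enter only through a term whose compression by each Landau projector is zero. Since $i[L,\tau]\equiv-(RG)[P]$, we obtain
\[
i[L,B]\equiv\tau^n\big((Rf)G-Z_fG-nf\,RG+\cF(\Omega S_f\Omega)\big)[P].
\]
By Lemma~\ref{lem:measure}, the limit of the time integral of $\langle(\partial_tB+i[L,B])u_\hbar,u_\hbar\rangle$ is the integral against $\mu$ of
\[
\sigma^{n+1}\partial_tf+\sigma^n\Big(Rf-\xi(Z_f)-nf\xi(R)+\tr\big(\cF(\Omega S_f\Omega)\Theta\big)\Big).
\]
The trace term vanishes almost everywhere. In case (i) this follows from Proposition~\ref{prop:high}. In case (ii) we take $n\geq1$, and it follows from Proposition~\ref{prop:landau}. As $\xi(Z_f)=f\xi(R)-\xi^\sharp f$, what remains is $\mathcal X\varphi$.

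In case (i) we conclude by \eqref{eq:heis}. In case (ii) we integrate over $t>0$, which produces the boundary term $-\langle B(0)u_\hbar^0,u_\hbar^0\rangle$. General test functions are reached by a partition of unity and by $C^1$ approximation with polynomials in $\sigma$, applied to $\varphi/\sigma$ in case (ii).
\end{proof}

\subsection{Propagation of the support}

\begin{proposition}\label{prop:support}
Under the assumptions of Proposition~\ref{prop:high}, we have $T\leq T^+(\omega)$.
\end{proposition}

\begin{proof}
Let $F$ be the support of $\mu$ in $(0,T)\times\sL$. It is nonempty, and it lies over $M\setminus\omega$ by \eqref{eq:limitobs}. For $y=(t,x,\sigma)\in F$, let
\[
\mathbf W(y)=\{\sigma\partial_t+R+\xi^\sharp-\sigma\xi(R)\partial_\sigma:\ \xi\in\Xi(x,\sigma)\}.
\]
These sets are compact, convex and uniformly bounded, and their graph is closed. Theorem~\ref{thm:egorov}(i) reads
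\begin{equation}\label{eq:stationary}
\int\big(W\varphi-\xi(R)\varphi\big)\,d\mu=0,
\end{equation}
where $W(y)\in\mathbf W(y)$ almost everywhere. We work in local coordinates, with the Euclidean distance.

We first show that if $y_0\in F$ is a nearest point to some point $p$, then $\mathbf W(y_0)$ contains a vector orthogonal to $p-y_0$. The function
\[
\phi(y)=|y_0-p|^2-|y-p|^2-|y-y_0|^2
\]
satisfies $\phi\leq-|y-y_0|^2$ on $F$, with $\phi(y_0)=0$ and $\nabla\phi(y_0)=2(p-y_0)$. Suppose the claim fails. By convexity and closedness of the graph, there are a sign and $\delta>0$ such that $\pm W\phi\geq\delta$ almost everywhere near $y_0$. Let $\chi\geq0$ be supported in this neighborhood and equal to $1$ near $y_0$. Taking $\varphi=\chi e^{N\phi}$ in \eqref{eq:stationary} gives, for some $c>0$,
\[
(N\delta-C)\int\chi e^{N\phi}\,d\mu\leq\int|W\chi|\,e^{N\phi}\,d\mu\leq Ce^{-cN}.
\]
Since $y_0$ is in the support of $\mu$, the integral on the left is at least $c'e^{-cN/2}$ with $c'>0$. This is impossible for large $N$.

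We now construct trajectories by the proximal aiming method of \cite{CLSW}. Start from $p_0\in F$ and fix a sign and a step $\eps$. Given $p_n$, choose a nearest point $y_n\in F$ and $w_n\in\mathbf W(y_n)$ orthogonal to $p_n-y_n$. Set $p_{n+1}=p_n\pm\eps w_n$. Then
\[
\dist(p_{n+1},F)^2\leq\dist(p_n,F)^2+C\eps^2.
\]
On a short parameter interval, the polygonal lines thus stay within $O(\sqrt\eps)$ of $F$. A subsequence converges to a Lipschitz curve in $F$. Its velocity lies in $\pm\mathbf W$ almost everywhere, because $\mathbf W$ has convex values and a closed graph.

Consequently there is a maximal curve in $F$ solving $\dot y\in\mathbf W(y)$. Its $(x,\sigma)$ components form a Landau trajectory over $M\setminus\omega$, and $\dot t=\sigma$. If it is defined on an unbounded interval, then $T^+(\omega)=+\infty$. Otherwise it has a limit at each end, and by maximality $t\in\{0,T\}$ there. Then $\sigma$ does not vanish, $t$ is strictly monotone, and the duration equals $T$.
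\end{proof}

\section{Observability}\label{sect:obs}

\subsection{Solutions concentrated on a regular trajectory}

\begin{proposition}\label{prop:coherent}
Let $\gamma:[0,T]\to\sL_{\rm reg}$ be an integral curve of the field $\mathcal Z$ of \eqref{eq:regular}. There is an admissible family such that $u_\hbar^0\rightharpoonup0$ and $\mu_t=\delta_{\gamma(t)}$ for almost every $t\in(0,T)$.
\end{proposition}

\begin{proof}
Write $\gamma(0)=(x_0,\sigma_0)$ and take a Darboux chart centered at $x_0$. Since $1/\sigma_0$ is an eigenvalue of $H_{x_0}$, there is a nonzero Schwartz function $\psi$ on $\R^{2d}$ such that
\[
-\sum G^{kl}(x_0)X_kX_l\big(e^{i\sigma_0r}\psi(z)\big)=e^{i\sigma_0r}\psi(z).
\]
Indeed, the unitary equivalence used in Proposition~\ref{prop:landau} is metaplectic, so it preserves the Schwartz space. Let $\chi_1,\chi_2$ be cutoffs equal to $1$ near the origin, and set
\[
u_\hbar^0=c_\hbar\,\chi_1(z)\,\chi_2(r/\hbar)\,e^{i\sigma_0r/\hbar^2}\,\psi(z/\hbar),
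\]
where $c_\hbar$ normalizes $u^0_\hbar$. Pass to the variables $(z',r')=(z,r)/\hbar$ and conjugate by the exponential. Then $\tau$ becomes $\sigma_0-i\hbar\partial_{r'}$, and $P_k$ becomes
\[
-i\partial_{z'_k}-\tfrac12(\Omega z')_k(\sigma_0-i\hbar\partial_{r'}).
\]
Taylor's formula for $G$ gives $A(\Lh-1)u_\hbar^0=O(\hbar)$ for every $A\in\cA$. The family is therefore admissible. It tends weakly to zero and satisfies the assumption of Theorem~\ref{thm:egorov}(ii).

Let $f\in C_c^\infty(\R\times\sL_{\rm reg})$. Extend it to a smooth function $\tilde f$ supported in an open subset of $\{\sigma>0\}$ that meets $\R\times\sL$ only at regular points. For $\varphi=\tilde f/\sigma$, Lemma~\ref{lem:Xi}(ii) gives $\mathcal X\varphi=(\partial_t+\mathcal Z)f$ almost everywhere. Hence
\[
\int_{t>0}(\partial_t+\mathcal Z)f\,d\mu=-f(0,\gamma(0)).
\]
Take $f=\theta(t)\,f_0\circ\exp(-t\mathcal Z)$, with $f_0$ supported near $\gamma(0)$ and $\theta\in C_c^\infty(-\eps,T)$. We find that
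\[
\int f_0\circ\exp(-t\mathcal Z)\,d\mu_t=f_0(\gamma(0))
\]
for almost every $t\in(0,T)$. Letting $f_0$ decrease to the indicator function of $\gamma(0)$ gives $\mu_t(\{\gamma(t)\})=1$.
\end{proof}

\subsection{High-frequency estimate}

\begin{proposition}\label{prop:weak}
If {\rm(G)} holds and $T>T^+(\omega)$, then for all $u^0\in L^2(M)$,
\begin{equation}\label{eq:weak}
\|u^0\|^2\leq C\int_0^T\|a\,e^{-itL}u^0\|^2\,dt+C\|L^{-1/2}u^0\|^2.
\end{equation}
\end{proposition}

\begin{proof}
Fix $T'\in(T^+(\omega),T)$. There are $C$ and $k_0\geq2$ such that \eqref{eq:obs} holds in time $T'$ whenever $u^0$ has its spectrum in $[(k-1)^2,(k+1)^2]$ for some integer $k\geq k_0$. Otherwise we would obtain an admissible family, with $\hbar=1/k$, contradicting Proposition~\ref{prop:support}. By unitarity, the same estimate holds on any time interval of length $T'$.

Choose a real $\chi\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\chi(\cdot-k)^2=1$, and set $\chi_k(\lambda)=\chi(\sqrt{\lambda_+}-k)$ for $k\geq k_0$. Let $\theta\in C_c^\infty((0,T);[0,1])$ equal $1$ on an interval of length $T'$. For $u=e^{-itL}u^0$ we have $\chi_k(L)u=\chi_k(i\partial_t)u$, and $\chi_k(i\partial_t)$ commutes with $a$. With norms in $L^2(\R\times M)$ on the right-hand side, this gives
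\[
\|\chi_k(L)u^0\|^2\leq C\|\chi_k(i\partial_t)(\theta au)\|^2+C\|[\theta,\chi_k(i\partial_t)]u\|^2.
\]
The first terms sum to at most $C\|\theta au\|^2$. For the second terms, expand $u^0$ in eigenfunctions. For an eigenvalue $\lambda\geq1$, Plancherel's theorem gives
\begin{align*}
\sum_k\big\|[\theta,\chi_k(i\partial_t)]e^{-i\lambda t}\big\|_{L^2(\R)}^2
&=\frac1{2\pi}\int|\hat\theta(s)|^2\sum_k|\chi_k(\lambda)-\chi_k(\lambda-s)|^2\,ds\\
&\leq\frac C\lambda\int s^2|\hat\theta(s)|^2\,ds.
\end{align*}
So these terms sum to at most $C\|L^{-1/2}u^0\|^2$. The same quantity controls the part of $u^0$ with spectrum below $k_0^2$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:general}}

We begin with Theorem~\ref{thm:general}(i). Let $\sN_T$ be the space of $u^0$ such that $ae^{-itL}u^0=0$ on $(0,T)$. Fix $T'\in(T^+(\omega),T)$. Since $L^{-1/2}$ is compact, \eqref{eq:weak} shows that $\sN_{T'}\supset\sN_T$ is finite-dimensional.

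Let $u^0\in\sN_T$. For small $\eps>0$, the vectors $\eps^{-1}(e^{-i\eps L}-1)u^0$ belong to $\sN_{T'}$ and are bounded for the norm $\|L^{-1}\cdot\|$. All norms on $\sN_{T'}$ being equivalent, they are bounded in $L^2$. So $u^0$ is in the domain of $L$, and differentiating in time gives $Lu^0\in\sN_T$. Thus $\sN_T$ is spanned by eigenfunctions, which means that $\sN_T=\sN$.

Suppose that \eqref{eq:obs} fails on $\sN^\perp$. Then there is a normalized sequence in $\sN^\perp$ whose observations tend to zero. Any weak limit point is nonzero by \eqref{eq:weak}, and belongs to $\sN_T\cap\sN^\perp=\{0\}$. This contradiction proves (i).

For Theorem~\ref{thm:general}(ii), parametrize the regular trajectory by time and apply Proposition~\ref{prop:coherent}. By \eqref{eq:limitobs}, $\int_0^T\|au_\hbar\|^2dt\to0$. Since $u_\hbar^0\rightharpoonup0$, projecting it onto a closed subspace of finite codimension changes it by $o(1)$ in norm. So \eqref{eq:obs} fails on that subspace.

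Assume now that the $b_j$ are constant. By Lemma~\ref{lem:Xi}(iii), the Landau trajectories are the Reeb orbits, with $\sigma$ constant and $|\sigma|\leq1/E_0$. Hence
\[
T^+(\omega)=\ell(\omega)/E_0,
\]
and Theorem~\ref{thm:main}(i) follows. If $T\leq\ell(\omega)/E_0$, the compact set $M\setminus\omega$ contains a Reeb segment of length $E_0T$. With $\sigma=1/E_0$, it is a regular trajectory of duration $T$. This gives Theorem~\ref{thm:main}(ii).

Finally, Bony's theorem \cite{Bony} concerns operators $\sum Y_j^2+Y_0+c$ with analytic coefficients, where the $Y_j$ with $j\geq1$ are bracket generating. It states that a solution on a connected open set that vanishes near a point vanishes identically. For analytic data, applied locally to the original operator $L-\lambda$, it gives $\sN=\{0\}$. This completes the proofs. \qed

\appendix

\section{An eigenfunction vanishing on an open set}\label{sect:ucp}

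We prove Theorem~\ref{thm:ucp}. We start from an eigenfunction in the lowest Landau level and replace its tail by modes of increasing frequency. Gluing modes in shrinking layers is the method of Pli\'s \cite{Plis} and Miller \cite{Mil}. For elliptic operators it produces H\"older coefficients. Here, as in \cite{Bah}, the contact structure allows errors that vanish to infinite order, and we absorb them into the metric.

\subsection{The modes}

On $\mathbb S^3$ we use the coordinates $x=|z_1|^2-|z_2|^2$ and $\phi_j=\arg z_j$. The volume is a multiple of $dx\,d\phi_1d\phi_2$. An orthonormal frame of $\cD$ for the round metric is
\[
X=2\sqrt{1-x^2}\,\partial_x,\qquad Y=\frac{(1-x)\partial_{\phi_1}-(1+x)\partial_{\phi_2}}{\sqrt{1-x^2}}.
\]
The round subLaplacian is $\Delta=4\partial_x(1-x^2)\partial_x+Y^2$, and $\nabla$ denotes the round horizontal gradient. For $k\geq k_0$, with $k_0$ large, let
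\[
m_k=5k^5+6k^4,\qquad n_k=5k^5-6k^4,\qquad\vartheta_k=m_k\phi_1+n_k\phi_2.
\]
Then $Y\vartheta_k=\kappa_k/\sqrt{1-x^2}$, where $\kappa_k(x)=2k^4(6-5kx)$. Let $J_k=[\frac1{k+1},\frac1k]$. Expanding in $1/k$, we find
\begin{equation}\label{eq:kappa}
\begin{aligned}
\kappa_k&=2k^4+O(k^3)&&\text{on }J_k\cup J_{k-1},\\
\kappa_k-\kappa_{k+1}&=2k^3+O(k^2)&&\text{on }J_k.
\end{aligned}
\end{equation}
Here and below, constants do not depend on $k$ or $k_0$.

Set $E=20k_0^5$ and $\mathsf D=2(1-x^2)\partial_x$. For $w_k(x)>0$, write $\mathsf D\log w_k=\kappa_k+y_k$. The function $u_k=w_k\cos\vartheta_k$ solves $(\Delta+E)u_k=0$ if and only if
\[
\mathsf Dy_k+2\kappa_ky_k+y_k^2=(1-x^2)(20k^5-E).
\]
For $k=k_0$ we take $y_k=0$. Then $u_{k_0}$ is a multiple of $\operatorname{Re}(z_1^{m_{k_0}}z_2^{n_{k_0}})$, which is smooth on $\mathbb S^3$. For $k>k_0$ we solve the equation on $J_k\cup J_{k-1}$, with $y_k=0$ at the left endpoint. The right-hand side lies in $[0,20k^5]$, and $\kappa_k\geq k^4$, so $0\leq y_k\leq10k$ by comparison. The equation also shows that each derivative of $w_k$ is bounded by a power of $k$ times $w_k$.

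Normalize the $w_k$ so that $w_k=w_{k+1}$ at the midpoint of $J_k$. By \eqref{eq:kappa}, $\partial_x\log(w_k/w_{k+1})\geq ck^3$ on $J_k$. Hence
\begin{equation}\label{eq:dominant}
\begin{aligned}
w_k&\leq e^{-ck}w_{k+1}&&\text{on the left third of }J_k,\\
w_{k+1}&\leq e^{-ck}w_k&&\text{on the right third of }J_k.
\end{aligned}
\end{equation}
Moreover $\partial_x\log w_k$ is comparable to $k^4$. The values at successive midpoints therefore decrease by factors at most $e^{-ck^2}$, and $\sup w_k$ decays faster than any power of $k$.

\subsection{Gluing}

For $k>k_0$, let $\chi_k(x)$ be a cutoff supported in the interior of $J_k\cup J_{k-1}$, with derivatives bounded by powers of $k$. We require $\chi_k=1$ there, except in the left third of $J_k$ and the right third of $J_{k-1}$. Define $\chi_{k_0}$ in the same way on $J_{k_0}$, and let it equal $1$ for $x\geq1/k_0$. The function
\[
u=\sum_{k\geq k_0}\chi_ku_k
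\]
is smooth on $\mathbb S^3$, is not identically zero, and vanishes for $x\leq0$. We have $(\Delta+E)u=\sum f_k(x)\cos\vartheta_k$, where $f_k$ is supported in the support of $\chi_k'$. Consequently
\[
(\Delta+E)u=\dv W,\qquad W=\sum_k\frac{\sqrt{1-x^2}\,f_k}{\kappa_k}\,\sin\vartheta_k\;Y.
\]

The horizontal field $W$ is supported in the outer thirds of the intervals $J_k$. On each of these, one mode $u_j$ dominates the other by \eqref{eq:dominant}, and $\chi_j=1$. The gradient of this mode does not vanish:
\[
|\nabla u_j|^2=\frac{w_j^2}{1-x^2}\big((\kappa_j+y_j)^2\cos^2\vartheta_j+\kappa_j^2\sin^2\vartheta_j\big)\geq j^8w_j^2.
\]
So $|\nabla u|\geq w_j$ there. Each derivative of $\nabla u$ is bounded by a power of $k$ times $w_j$, and each derivative of $W$ by a power of $k$ times $e^{-ck}w_j$.

On these regions let $e=\nabla u/|\nabla u|$, let $e^\perp$ be its rotation in $\cD$, and write $-W/|\nabla u|=\alpha e+\beta e^\perp$. Define an endomorphism of $\cD$, in the basis $(e,e^\perp)$, by
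\[
\mathsf a=\begin{pmatrix}1+\alpha&\beta\\ \beta&\dfrac{1+\beta^2}{1+\alpha}\end{pmatrix},
\]
and set $\mathsf a=I$ elsewhere. Over $J_k$, every derivative of $\mathsf a-I$ is bounded by a power of $k$ times $e^{-ck}$. So $\mathsf a$ is smooth on $\mathbb S^3$ and tends to $I$ in $C^\infty$ as $k_0\to\infty$. It is symmetric and positive, has determinant one, and satisfies $\mathsf a\nabla u=\nabla u-W$. Therefore
\[
\dv(\mathsf a\nabla u)=\Delta u-\dv W=-Eu.
\]
If $g_0$ denotes the round metric, then $g=g_0(\mathsf a^{-1}\cdot,\cdot)$ proves Theorem~\ref{thm:ucp}(i).

\subsection{An invisible eigenfunction}

Let $B$ be a closed ball as in Proposition~\ref{prop:ball}, valid for all metrics $C^1$-close to $g_0$. Choose a CR dilation $\Psi$ of $\mathbb S^3$, with repelling fixed point in $\{x<0\}$, that maps $\{x\geq0\}$ into $B$. It preserves $\cD$, and $\Psi_*g_0=e^{2h}g_0$ for a smooth function $h$.

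With $g$ and $u$ as above, set
\[
\tilde g=e^{-2h}\Psi_*g,\qquad\tilde\nu=e^{-2h}\Psi_*\nu,\qquad V=-Ee^{2h}.
\]
The metric $\tilde g$ has the same area form as $g_0$, so $b_1$ is constant, and $\tilde g\to g_0$ as $k_0\to\infty$. The function $u\circ\Psi^{-1}$ is supported in $B$ and lies in the kernel of the operator $L$ defined by $\tilde g,\tilde\nu,V$. Take a smooth $a\geq0$ with $\omega=\mathbb S^3\setminus B$. For large $k_0$, Proposition~\ref{prop:ball} gives (G) and $\ell(\omega)<\infty$, while $\sN\neq\{0\}$. This proves Theorem~\ref{thm:ucp}(ii). \qed

\end{document}
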